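\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Orb}{\mathscr{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\cF}{\mathcal{F}}
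\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ext}{Ext}

\title{Effectivity of formal moduli for varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every equicharacteristic formal deformation of a smooth
projective variety of general type is effective. Hence the stack of
unpolarized proper algebraic spaces over any field is algebraic near such a
variety. In characteristic zero we allow canonical singularities, which proves
a conjecture of Koll\'ar. In positive characteristic the minimal model program
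is replaced by a Morse inequality for line bundles that do not extend to the
deformation.
\end{abstract}
\maketitle

\section*{Introduction}
Artin's criteria \cite{Art69,Art74} reduce the construction of a moduli stack
to a list of local conditions. After the work of Hall and Rydh \cite{HR}, the
conditions that concern homogeneity, deformations and obstructions are well
understood. The remaining one is effectivity: formal families should come from
actual families. For the stack of all proper algebraic spaces this is the only
condition that fails, and it does so already at K3 surfaces. The usual remedy
is to add a polarization, but this changes the deformation theory.

It is natural to expect that varieties of general type need no polarization.
If the canonical bundle is ample, this is Grothendieck's algebraization
theorem, and Artin treated surfaces in \cite[\S5]{Art74}. In general, ample
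line bundles on the closed fiber need not extend to the deformation. The
canonical bundle does extend, but its powers may have as much higher cohomology
as they have sections. Over the complex numbers, Koll\'ar used the minimal
model program to show that the sections extend nevertheless. He conjectured
that a projective variety of general type with canonical singularities has an
algebraic versal deformation \cite[Conj.~15]{Kol}.

We prove this conjecture, as well as its analogue for smooth varieties of any
dimension in any positive characteristic. Here \emph{general type} means that
the canonical divisor is big.

\begin{mainthm}
Let $X$ be a projective, geometrically integral variety of general type over a
field $k$. Let $R$ be a complete local noetherian ring with residue field $k$.
Assume one of the following.
\begin{enumerate}
\item\label{main:p} The characteristic of $k$ is $p>0$, the variety $X$ is
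smooth, and $p$ is nilpotent in~$R$.
\item\label{main:0} The characteristic of $k$ is zero and $X$ has canonical
singularities.
\end{enumerate}
Then every formal deformation of $X$ over $R$ is the completion of a proper and
flat algebraic space over $R$.
\end{mainthm}

\begin{maincor}
Let $X$ be as in the Main Theorem. The miniversal formal deformation of $X$
over $k$ is induced by a proper and flat algebraic space over a $k$-scheme of
finite type. In the stack of proper algebraic spaces over $k$, the point $X$
has an open neighborhood that is an algebraic stack, locally of finite type
over~$k$.
\end{maincor}

Most of the paper concerns case~\eqref{main:p}, where neither minimal models
nor resolutions are known to exist and Kodaira vanishing is false. The proof
has three steps. In the first two, $\fX$ is a formal deformation of $X$ over
$k[[t]]$.
{\renewcommand{\theenumi}{\roman{enumi}}
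\begin{enumerate}
\item\label{step:morse} We attach a volume $v(\beta)$ on $\fX$ to every divisor
class $\beta$ on $X$, whether or not it extends, and prove a Morse inequality
for it (Theorem~\ref{thm:morse}).
\item\label{step:siu} For $L$ ample on $X$, we show that $v(L+xK_X)$ grows at
least like $x^n\vol(K_X)$, where $n=\dim X$. This produces pluricanonical forms
on $\fX$ (Theorem~\ref{thm:big}).
\item\label{step:alg} We pass from enough sections of a line bundle to an
algebraization, over an arbitrary base (Propositions~\ref{prop:alg}
and~\ref{prop:moishezon}).
\end{enumerate}}
In case~\eqref{main:0}, Koll\'ar's theorem takes the place of the first two
steps.

Step~\eqref{step:morse} is an analogue of Demailly's transcendental Morse
inequality. It asserts the existence of certain coherent ideals on $\fX$,
although $\fX$ may carry no divisors other than $X$. What we can use is that
the $q$th power of a line bundle extends modulo $t^q$ when $q$ is a power of
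$p$. By minimizing an energy, we turn this into ideals that have the desired
positivity up to any prescribed $t$-adic depth. Test ideals put these in a
bounded family, and we take a limit.

Step~\eqref{step:siu} is based on Siu's inductive method for extending
pluricanonical forms \cite{Siu}. That method starts from an ample line bundle
on the total space, which we do not have. We can only run finitely many steps,
each to finite order in $t$, and positivity is then lost in a thin tube. The
tube is negligible for the intersection number that computes the derivative of
$v$, and the resulting differential inequality suffices.

Our argument does not cover formal liftings from characteristic $p$ to
characteristic zero, nor closed fibers that are not projective. These cases,
and the relation to earlier work, are discussed in
Section~\ref{sec:comparison}.

\subsection*{Outline}
Section~\ref{sec:models} sets up divisors and intersection numbers on blow-ups
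of $\fX$. Section~\ref{sec:test} contains a generation and extension theorem
for test ideals that requires positivity on only a part of the closed fiber.
The three steps are carried out in Sections~\ref{sec:morse}, \ref{sec:siu}
and~\ref{sec:alg}, and are combined in Section~\ref{sec:main}. Two standard
estimates are recorded in an appendix.

\subsection*{Notation}
All ideals are coherent. Line bundles are written additively, and a sheaf is
\emph{generated} if it is generated by its global sections. Curves are
integral and proper. We freely use the finiteness, comparison and existence
theorems of \cite[\textbf{III}]{EGA}. We also use Fujita's vanishing theorem:
if $\cF$ is coherent and $H$ is ample on a projective scheme over a noetherian
ring, then there is an $r$ such that $\cF\otimes(r'H+M)$ has no higher
cohomology for all $r'\geq r$ and all nef $M$ \cite[Thm.~1.5]{Kee}.

\section{Models, divisors, and intersection numbers}\label{sec:models}
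In Sections~\ref{sec:models}--\ref{sec:siu}, the field $k$ is algebraically
closed of characteristic $p$, and $\fX$ is a smooth and proper formal scheme
over $k[[t]]$. Its closed fiber $X$ is projective and connected of dimension
$n\geq1$. We write $\fX_N$ for the reduction modulo $t^N$ and $K$ for the
relative canonical bundle. We fix a very ample line bundle $L$ on $X$.

Put $\Lambda=\mathbb{Z}[1/p]$. A \emph{class} is an element of
$\Pic(X)\otimes\Lambda$. The letters $q,m,N,C,T$ denote elements of
$\{1,p,p^2,\dots\}$. The absolute $q$-Frobenius $F\colon\fX\to\fX$ is finite
and flat, and maps $\fX_{qN}$ to $\fX_N$. In particular, if $B$ is a line
bundle on $X$, then $F^*B$ is an extension of $qB$ to $\fX_q$.

A \emph{model} is the normalized blow-up $\pi\colon\fW\to\fX$ of a non-zero
ideal. Over an affine open $\spf A$, it is the completion of the normalized
blow-up of the excellent scheme $\spec A$. The divisor $W$ of $t$ on $\fW$ is a
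projective scheme of pure dimension $n$ without embedded points. It has a
unique component $X'$ that dominates $X$, and $X'$ has multiplicity one.

By a \emph{divisor} we mean a $\Lambda$-Cartier divisor on some model,
identified with its pull-backs to higher models. We write $D\leq D'$ if $D'-D$
is effective. The support $|D|$ of an effective divisor is a closed subset of
$W$. A divisor $G$ is \emph{vertical} if $-cW\leq G\leq cW$ for some $c$.

A non-zero ideal $\fa\subset\Orb_\fX$ defines an effective Cartier divisor
$Z(\fa)$. An \emph{ideal divisor} is a divisor of the form $Z(\fa)/q$. Ideal
divisors are stable under non-negative $\Lambda$-linear combinations. They are
also stable under minima, because
\[
\min\bigl(Z(\fa),Z(\fa')\bigr)=Z(\fa+\fa').
\]
If $Z=\min(Z_1,Z_2)$, then $|Z_1-Z|$ and $|Z_2-Z|$ are disjoint.

If $\beta$ is a class and $D$ is a divisor, then $\beta-D$ defines a numerical
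class on $W$. For $G$ vertical and effective, we say that $\beta-D$ is
\emph{nef on $|G|$} if it has non-negative degree on each curve in $|G|$. For
$G=W$ we just say \emph{nef}. These notions do not depend on the model. Note
that $W$ itself is numerically trivial.

\begin{lem}\label{lem:nef}
Let $\beta$ be a class.
\begin{enumerate}
\item\label{nef:eff} If $D\leq D'$ and the curve $\Gamma\subset W$ is not
contained in $|D'-D|$, then $(\beta-D)\cdot\Gamma\geq(\beta-D')\cdot\Gamma$.
\item\label{nef:min} If $Z_1,Z_2$ are ideal divisors and both $\beta-Z_i$ are
nef, then $\beta-\min(Z_1,Z_2)$ is nef.
\item\label{nef:gen} Let $t^N\fu\subset\fe\subset\fu$ be non-zero ideals and
let $B$ be a line bundle on $\fX_N$. If $(\fu/\fe)\otimes B$ is generated, then
$B-Z(\fu)$ is nef on $|Z(\fe)-Z(\fu)|$.
\end{enumerate}
\end{lem}
\begin{proof}
Part~\eqref{nef:eff} is clear and implies~\eqref{nef:min}.
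In~\eqref{nef:gen}, the sheaf $\pi^*(\fu/\fe)$ surjects onto the restriction of
$\Orb(-Z(\fu))$ to $Z(\fe)-Z(\fu)$.
\end{proof}

For a vertical divisor $G$ and numerical classes $\gamma_1,\dots,\gamma_n$ on
$W$, put
\[
(G\cdot\gamma_1\cdots\gamma_n)=\sum_E\ord_E(G)\,(E\cdot\gamma_1\cdots\gamma_n),
\]
where $E$ runs over the components of $W$. For $G=W$ we abbreviate this to
$(\gamma_1\cdots\gamma_n)$. By the projection formula, the sum can be computed
on any model on which the $\gamma_i$ are defined.

\begin{lem}\label{lem:int}
Let $\gamma_2,\dots,\gamma_n$ be numerical classes on $W$.
\begin{enumerate}
\item\label{int:sym} If $G$ and $G'$ are vertical, then
$(G\cdot G'\cdot\gamma_2\cdots\gamma_n)=(G'\cdot G\cdot\gamma_2\cdots\gamma_n)$.
In particular, $(G\cdot\gamma_2\cdots\gamma_n)=0$.
\item\label{int:pos} If $D$ is any effective divisor and the $\gamma_i$ are
nef, then $(D\cdot\gamma_2\cdots\gamma_n)\geq0$.
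\end{enumerate}
\end{lem}
\begin{proof}
We may assume that the divisors are effective and Cartier. Both sides
of~\eqref{int:sym} are computed from the class of
$\Orb_G\otimes^{\mathbf L}\Orb_{G'}$ in the Grothendieck group of coherent
sheaves on $W$. In~\eqref{int:pos}, the $t$-power torsion $\mathcal T$ of
$\Orb_D$ contributes zero to the class of $\Orb_D\otimes^{\mathbf L}\Orb_W$.
This class is therefore that of the sheaf $(\Orb_D/\mathcal T)\otimes\Orb_W$,
which has dimension at most $n-1$.
\end{proof}

\section{Test ideals and extension of sections}\label{sec:test}
The Cartier operator of $\fX$ and the form $dt$ give a trace map
$\Tr\colon F_*K\to K$. In local coordinates one sees that
\begin{equation}\label{eq:trace}
\Tr(t^{q-1}\sigma)|_X=\Tr_X(\sigma|_X).
\end{equation}
For an ideal $\fa$, we have $\Tr F_*(\fa K)=\fa^{[1/q]}K$, where $\fa^{[1/q]}$
is the smallest ideal whose $q$th Frobenius power contains $\fa$; see
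\cite[\S2]{BMS}. If $\fa\neq0$, then $\fa^{[1/q]}=\Orb$ for $q\gg0$.

For an effective Cartier divisor $D$, put $I(D)=\pi_*\Orb(-D)$. The \emph{test
ideal} of an ideal divisor $Z$ is the increasing union
\[
\tau(Z)=\bigcup_{q\gg0}I(qZ)^{[1/q]}.
\]

\begin{lem}\label{lem:tau}
Let $Z\leq Z'$ be ideal divisors and let $\fc$ be a non-zero ideal. Then
\[
\tau(Z')\subset\tau(Z),\quad \fc\,\tau(Z)\subset\tau(Z+Z(\fc)),\quad
\tau(Z+W)=t\,\tau(Z),\quad Z(\tau(Z))\leq Z.
\]
If $E$ is a fixed Cartier ideal divisor, then $\tau(Z)=I(qZ+E)^{[1/q]}$ for
$q\gg0$.
\end{lem}
\begin{proof}
The first three formulas are immediate. For $q\gg0$, the ideal $I(qZ)$
generates $\Orb(-qZ)$ and lies in $\tau(Z)^{[q]}$, which gives the fourth.
Finally, $I(E)\,I(qZ)^{[q']}\subset I(qq'Z+E)$. If $I(E)^{[1/q']}=\Orb$, we
obtain $I(qZ)\subset I(qq'Z+E)^{[1/q']}$, and the last assertion follows.
\end{proof}

\begin{prop}\label{prop:ext}
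Let $B$ be a line bundle on $\fX_N$. Let $Z'\leq Z''$ be ideal divisors such
that $G=Z''-Z'\leq NW$. Assume that $B-\varepsilon L-Z'$ and
$B-\varepsilon L-Z''$ are nef on $|G|$ for some $\varepsilon>0$, and put
\[
\cF=\bigl(\tau(Z')/\tau(Z'')\bigr)\otimes(K+B).
\]
\begin{enumerate}
\item\label{ext:gen} If $\varepsilon>n$, then $\cF$ is generated.
\item\label{ext:lift} Suppose that $\ord_{X'}Z'=0$ and $Z''\geq W$. Then there
is a non-zero ideal $\fe\subset\Orb_X$ with the following property. If $q\gg0$
and $\sigma\in H^0(X,K+qB)$ vanishes along $\fe\cdot I(qZ')\Orb_X$, then
$\Tr_X(\sigma)$ is the restriction of a section of~$\cF$.
\end{enumerate}
\end{prop}
\begin{proof}
We work on a model on which $Z'$ and $Z''$ are defined. It is the normalized
blow-up of an ideal $\fd$, and after dividing by a power of $t$ we have
$\fd\not\subset(t)$. Choose $a$ such that $aL-Z(\fd)$ is ample on $W$. Choose
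$q_0$ such that $q_0Z'$ and $G_0=q_0G/N$ are Cartier. Let $E=rZ(\fd)$, where
$r$ is large and independent of $q$.

For $0\leq i\leq N$, put $Z_i=Z'+(i/N)G$. This is a convex combination of $Z'$
and $Z''$, so it is an ideal divisor and $-Z_i$ is $\pi$-nef. By Fujita's
theorem, $\Orb(-qZ_i-E)$ has no higher direct images for $q\geq q_0$. For
$i<j$, consider
\[
\cG_{ij}=F_*\bigl(K\otimes I(qZ_i+E)/I(qZ_j+E)\bigr)\otimes B.
\]
Its cohomology is that of the line bundle $K+F^*B-qZ_i-E$ on the scheme
$q(Z_j-Z_i)$. This sheaf has a filtration whose quotients are line bundles on
$G_0$, with numerical classes
\[
r\bigl(aL-Z(\fd)\bigr)+\bigl(K+(q\varepsilon-ra)L\bigr)
+q(B-\varepsilon L-Z'-sG),\qquad 0\leq s\leq1.
\]
The last two summands are nef on $|G|$ when $q\gg0$. Filter $\Orb_{G_0}$ by
sheaves on the reduced scheme $|G|$, and take $r$ large enough for Fujita's
theorem to apply to these finitely many sheaves. Then $\cG_{ij}$ has no higher
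cohomology for $q\gg0$. By Lemma~\ref{lem:tau}, the trace maps $\cG_{0N}$ onto
$\cF$ for $q\gg0$.

For~\eqref{ext:gen}, note that $\cG_{i,i+1}$ is killed by $t$, since
$Z_{i+1}-Z_i\leq W$. The same computation shows that $\cG_{i,i+1}\otimes(-jL)$
has no higher cohomology for $0\leq j\leq n$. So $\cG_{i,i+1}$ is $0$-regular
on $X$, and hence generated. The exact sequences
\[
0\to\cG_{i+1,N}\to\cG_{iN}\to\cG_{i,i+1}\to0
\]
are exact on global sections. By descending induction, $\cG_{0N}$ is generated.

For~\eqref{ext:lift}, we have $X'\subset G_0$. We take $r$ large enough for
Fujita's theorem to apply to the ideal of $X'$ in $G_0$ as well, and put
$\fe=\fd^r\Orb_X$. Then $\sigma$ pulls back to a section of $K+qB-qZ'-E$ on
$X'$, and this lifts to a section $\tilde\sigma$ of $\cG_{0N}$.
By~\eqref{eq:trace}, the section $\Tr(t^{q-1}\tilde\sigma)$ of $\cF$ restricts
to $\Tr_X(\sigma)$.
\end{proof}

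\section{A Morse inequality for classes that do not extend}\label{sec:morse}
\begin{defn}
An ideal divisor $Z$ is \emph{admissible} for a class $\beta$ if
$\ord_{X'}Z=0$ and $\beta-Z$ is nef. We put
\[
v(\beta)=\sup\bigl\{(X'\cdot(\beta-Z)^n) : Z\text{ is admissible for }\beta\bigr\},
\]
and $v(\beta)=0$ if there is no such $Z$.
\end{defn}

We have $v(q\beta)=q^nv(\beta)$, and $v$ does not decrease when a nef class is
added to $\beta$. The main result of this section is the following.

\begin{thm}\label{thm:morse}
Let $\alpha$ and $\nu$ be classes, with $\nu$ nef. Let $Z_0$ be admissible for
$\alpha$ and put $P=\alpha-Z_0$. Then
\[
v(\alpha-\nu)\geq(P^n)-n(P^{n-1}\cdot\nu).
\]
\end{thm}

Write $\beta=\alpha-\nu$ and let $w$ be the right-hand side, which we may
assume is positive. Since $w$ depends continuously on $\nu$, it is enough to
show that $v(\beta+\varepsilon L)\geq w$ for all positive
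$\varepsilon\in\Lambda$ when $\nu$ is ample. After scaling, $\alpha$ and $\nu$
are line bundles and $\nu$ is very ample.

For $c\in\Lambda_{\geq0}$, let $\cS_c$ be the set of ideal divisors $Z$ such
that
\begin{enumerate}
\item[(a)] $Z-Z_0$ is vertical and $Z\leq Z_0+cW$;
\item[(b)] $\alpha-Z$ is nef; and
\item[(c)] $\beta-Z$ is nef on $|Z_0+cW-Z|$.
\end{enumerate}
This set contains $Z_0+cW$. Moreover,
\begin{equation}\label{eq:min}
Z\in\cS_c,\quad Z'\in\cS_{c'},\quad c\leq c'
\quad\Longrightarrow\quad Z''=\min(Z,Z')\in\cS_c.
\end{equation}
Only (c) needs comment. A curve $\Gamma\subset|Z_0+cW-Z''|$ fails to lie in one
of $|Z-Z''|$ and $|Z'-Z''|$, say the latter. Then
$\Gamma\subset|Z_0+c'W-Z'|$, and Lemma~\ref{lem:nef}\eqref{nef:eff} applies.

\begin{lem}\label{lem:depth}
For every $C$, there are $Z_C\in\cS_C$ and $q\geq C$ such that $qZ_C$ is
Cartier and
\[
h^0\bigl(X,I(qZ_C)\Orb_X\otimes q\beta\bigr)\geq(w-1/C)\,q^n/n!.
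\]
\end{lem}
\begin{proof}
Fix a model on which $Z_0$ is defined, and choose $c_0$ such that
$\ord_EZ_0\leq c_0\ord_EW$ for each component $E$ of its closed fiber. Then
\begin{equation}\label{eq:lower}
Z\geq Z_0-c_0W\qquad\text{for all $Z\in\cS_C$ and all $C$}.
\end{equation}
Indeed, let $Z=Z(\fa)/q$ and let $f$ be a local section of $\fa$. On the fixed
model, $\operatorname{div}f-qZ_0+qc_0W$ has non-negative order along each $E$.
By (a), this also holds along all other prime divisors. So it is effective by
normality.

Define the \emph{energy} of $Z\in\cS_C$ as
\[
e(Z)=\sum_{i=0}^n\bigl((Z-Z_0)\cdot(\alpha-Z)^i\cdot P^{n-i}\bigr).
\]
It is bounded below by~\eqref{eq:lower}. Expanding with
Lemma~\ref{lem:int}\eqref{int:sym}, we get for $Z'\leq Z$ in $\cS_C$ that
\begin{equation}\label{eq:energy}
\begin{split}
e(Z)-e(Z')&=\sum_{i=0}^n\bigl((Z-Z')\cdot(\alpha-Z)^i\cdot(\alpha-Z')^{n-i}\bigr)\\
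&\geq\bigl((Z-Z')\cdot(\alpha-Z)^n\bigr).
\end{split}
\end{equation}
Fix $Z\in\cS_C$ whose energy is within $1/(4C)$ of the infimum. Let $\fW$ be
the normalized blow-up of an ideal that defines $Z$, so that $-Z$ is
$\pi$-ample.

For $q\gg0$, consider the sheaf $\cF=\bigl(I(qZ)/t^qI(qZ)\bigr)\otimes F^*\beta$
on $\fX_q$. It is flat over $k[t]/t^q$, and
$H^i(\cF/t\cF)=H^i(W,q(\beta-Z))$. By Lemmas~\ref{lem:free}
and~\ref{lem:count}, there is a free submodule $M\subset H^0(\cF)$ of rank at
least $wq^n/n!-o(q^n)$ such that $M/tM$ injects into $H^0(W,q(\beta-Z))$.

For $s\in M$, let $\fu_s$ be the ideal generated by $t^qI(qZ)$ and local lifts
of $s$, and put $Z_s=Z(\fu_s)/q$. Then $Z\leq Z_s\leq Z+W$. By
Lemma~\ref{lem:nef}, the class $\beta-Z_s$ is nef on $|Z+W-Z_s|$, and on every
other curve its degree is at least that of $\beta-Z$. It follows that
$Z_s\in\cS_{C+1}$.

Map $M$ to the stalk of $F^*\beta$ at the generic point of $\fX_q$, which is a
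free $k[t]/t^q$-module. By the theory of elementary divisors, $M$ has a basis
$(s_i)$ with images $t^{a_i}u_i$, where $0\leq a_i\leq q$ and the $u_i$ with
$a_i<q$ are linearly independent modulo $t$. As $\fX$ is normal, we have
$\fu_{s_i}\subset(t^{a_i})$. Thus
\[
Z^{(i)}=Z(t^{-a_i}\fu_{s_i})/q=Z_{s_i}-(a_i/q)W
\]
is an ideal divisor, and it belongs to $\cS_{C+1-a_i/q}$. Let $Z_C$ be the
minimum of $Z$ and all the $Z^{(i)}$. Then $Z_C\in\cS_C$ by~\eqref{eq:min}. The
$u_i$ with $a_i<q$ give independent sections of
$I(qZ_C)\Orb_X\otimes q\beta$.

It remains to bound the size of $J=\{i:a_i=q\}$. Let $\mathcal E$ be the set of
components of $W\subset\fW$ at whose generic point some $s_i$, $i\in J$, is
non-zero modulo $t$. Let $W_{\mathcal E}$ be the schematic closure in $W$ of
these generic points. For $E\in\mathcal E$ and a suitable $i\in J$, we have
$\ord_E(Z_{s_i}-Z)<\ord_E(W)/q$. Hence $\ord_E(Z-Z_C)\geq\ord_E(W)/2$.
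By~\eqref{eq:energy} and the choice of $Z$,
\[
(W_{\mathcal E}\cdot(\alpha-Z)^n)\leq2\bigl(e(Z)-e(Z_C)\bigr)\leq1/(2C).
\]
Since $W$ has no embedded points, the $s_i$ with $i\in J$ remain independent on
$W_{\mathcal E}$. There are only finitely many possibilities for $\mathcal E$,
so Lemma~\ref{lem:count} gives $\#J\leq q^n/(2C\,n!)+o(q^n)$. This proves the
lemma for $q\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:morse}]
We only consider $C>\max(c_0,1/w)$; in particular $\ord_{X'}Z_C=0$. Choose a
multiple $A$ of $pL$ such that $K+A$ is very ample and
$A-(n+1)L-\nu+s\beta$ is nef for $0\leq s\leq1$. Fix $m\geq p$. Then
$B=m\beta+A$ extends to $\fX_p$. For $\lambda\in\Lambda\cap(m-1,m]$, put
\[
\ft_C(\lambda)=\sum_{C'\geq C}\tau(\lambda Z_{C'}).
\]

We first show that these ideals converge as $C\to\infty$. Given $N$, let $B'$
be an extension to $\fX_N$ of a multiple of $NL$ such that
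$B'-(n+1)L-\lambda\alpha$ is nef. By (b) and
Proposition~\ref{prop:ext}\eqref{ext:gen}, applied to
$\lambda Z_{C'}\leq\lambda Z_{C'}+NW$, all the sheaves
$\ft_C(\lambda)\Orb_{\fX_N}\otimes(K+B')$ are generated. They decrease with $C$
and their spaces of sections are finite-dimensional, so they stabilize. Hence
there is an ideal $\ft(\lambda)$ such that, for each $N$,
\begin{equation}\label{eq:limit}
\ft(\lambda)+(t^N)=\ft_C(\lambda)+(t^N)\qquad\text{for }C\gg0.
\end{equation}
The ideals $\ft(\lambda)$ increase as $\lambda$ decreases. Since $\fX$ is
noetherian, there are $\lambda'<\lambda$ with $\ft(\lambda')=\ft(\lambda)$.
Call this ideal $\ft$.

Next we show that $(\ft/t\ft)\otimes(K+B)$ is generated. Take
\[
Z'=\lambda Z_C,\qquad Z''=(\lambda-1/C)Z_C+Z_0/C+W.
\]
Then $G=Z''-Z'=(Z_0+CW-Z_C)/C$, and $0\leq G\leq pW$ by~\eqref{eq:lower}. Put
$A_1=A-(n+1)L+(m-\lambda)\beta$. Numerically,
\begin{align*}
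B-(n+1)L-Z'&=\lambda(\beta-Z_C)+A_1,\\
B-(n+1)L-Z''&=(\lambda-1/C)(\beta-Z_C)+P/C+(A_1-\nu/C).
\end{align*}
Both are nef on $|G|$ by (c), so Proposition~\ref{prop:ext}\eqref{ext:gen}
applies. For $C\gg0$ we also have $\tau(Z'')\subset t\,\tau(\lambda'Z_C)$.
Summing over $C'\geq C$, we find that the image of $\ft_C(\lambda)$ in
$\Orb/\bigl(t\,\ft_C(\lambda')+(t^N)\bigr)$ is generated after twisting by
$K+B$. By~\eqref{eq:limit}, this image is $\ft/\bigl(t\ft+\ft\cap(t^N)\bigr)$
for $C\gg0$. By the Artin--Rees lemma, that is $\ft/t\ft$ when $N$ is large.

By~\eqref{eq:limit}, we have $\ft\Orb_X\supset\tau(mZ_C)\Orb_X$ for $C\gg0$.
Since $Z(\tau(mZ_C))\leq mZ_C$, this ideal is non-zero. Thus $Z(\ft)$ is
admissible for $K+B$ by Lemma~\ref{lem:nef}\eqref{nef:gen}. Let $D$ be the
divisor of $\ft\Orb_X$ on its normalized blow-up $X_1\to X$. For $C\gg0$, we
have $D\leq mZ_C|_{X'}$ on a common birational model. Lemma~\ref{lem:depth}
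therefore gives
\[
h^0\bigl(X_1,(q/m)(m\beta-D)\bigr)\geq(w-1/C)\,q^n/n!
\]
for some $q\geq C$. So $\vol(m\beta-D)\geq wm^n$. The divisor $K+A+m\beta-D$ is
nef, so its self-intersection is its volume, which is at least $wm^n$. We
conclude that $v\bigl(\beta+(K+A)/m\bigr)\geq w$. As $A$ does not depend on
$m$, the theorem follows.
\end{proof}

We will use the theorem in the following form.

\begin{cor}\label{cor:perturb}
Let $\beta,\gamma,H$ be classes such that $H\pm\beta$ and $H\pm\gamma$ are nef.
Let $Z$ be admissible for $\beta$ and put $P=\beta-Z$. Then
$(H\cdot P^{n-1})\leq(H^n)$, and for $s\in\Lambda\cap[0,1]$ we have
\[
v(\beta+s\gamma)\geq(P^n)+ns(Z\cdot P^{n-1})+ns(\gamma\cdot P^{n-1})-cs^2,
\]
where $c$ depends only on $n$ and $(H^n)$.
\end{cor}
\begin{proof}
The classes $Q=\beta+\gamma+2H$ and $4H-Q$ are nef, and $H-P$ is the sum of a
nef class and an effective divisor. By Lemma~\ref{lem:int}\eqref{int:pos}, we
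have $(P^aQ^bH^{n-a-b})\leq4^b(H^n)$. Apply Theorem~\ref{thm:morse} with
$\alpha=\beta+s\gamma+2sH$, $\nu=2sH$ and $Z_0=(1-s)Z$, and expand
$\alpha-Z_0=(1-s)P+sQ$ in powers of $s$.
\end{proof}

\section{Adding the canonical class}\label{sec:siu}
In this section we assume that $K_X$ is big, and put $\kappa=\vol(K_X)^{1/n}$.

\begin{thm}\label{thm:big}
We have
\[
\limsup_{a\to\infty}\ \frac{n!}{a^n}\operatorname{rank}H^0(\fX,aK)=\vol(K_X).
\]
For some $a$, there are $n+1$ sections of $aK$ on $\fX$ that are algebraically
independent over $k[[t]]$.
\end{thm}

Let $\beta$ be a class with $v(\beta)>0$. By Theorem~\ref{thm:morse}, there is
a divisor $Y$ that is admissible for $\beta-\varepsilon L$ for some
$\varepsilon>0$. Replacing an admissible divisor $Z$ by a smaller admissible
one does not decrease $(X'\cdot(\beta-Z)^n)$. So, by taking minima, we find
divisors $Y\geq Z_1\geq Z_2\geq\cdots$ that are admissible for $\beta$ and
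satisfy
\[
(X'\cdot P_j^n)\to v(\beta),\qquad\text{where }P_j=\beta-Z_j.
\]
We fix these data until the end of Proposition~\ref{prop:derivative}. Put
\[
\Psi_T=\min(Y,TW)/T,
\]
so that $0\leq\Psi_T\leq W$. The components of $W$ that do not lie in
$|W-\Psi_T|$ form the tube mentioned in the introduction.

\begin{lem}\label{lem:tube}
We have $(\beta\cdot P_j^{n-1})\to v(\beta)$ as $j\to\infty$, and
\[
\lim_{T\to\infty}\ \sup_j\ (\Psi_T\cdot L\cdot P_j^{n-1})=0.
\]
\end{lem}
\begin{proof}
Corollary~\ref{cor:perturb} gives
$v(\beta)\geq(P_j^n)+ns(Z_j\cdot P_j^{n-1})-cs^2$ for all
$s\in\Lambda\cap[0,1]$. Since $(P_j^n)\geq(X'\cdot P_j^n)$ and
$(Z_j\cdot P_j^{n-1})\geq0$, we get $(P_j^n)\to v(\beta)$ and
$(Z_j\cdot P_j^{n-1})\to0$. This proves the first assertion.

For the second, we show by induction on $a$ that
$\sup_j(\Psi_T\cdot P_j^a\cdot\theta)\to0$ whenever $\theta$ is a product of
$n-a$ fixed nef classes on a model. If $a=0$, we compute on that model and use
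$\ord_E\Psi_T\leq\ord_E(Y)/T$.

Let $a>0$, and let $H$ be an ample class with $H-\beta$ nef. By
Lemma~\ref{lem:int}\eqref{int:pos}, the numbers $(P_j^a\cdot\theta)$ increase
with $j$ and are bounded. Given $\eta>0$, choose $i$ such that
$(P_i^a\cdot\theta)$ is within $\eta$ of their limit. The case $a=0$ takes care
of all $j\leq i$. For $j>i$, put
\[
\Delta=Z_i-Z_j,\qquad \Delta'=\min(\Delta,TW),\qquad
\Sigma=\sum_{b=0}^{a-1}P_j^bP_i^{a-1-b}\theta.
\]
Then $P_j^a\theta-P_i^a\theta=\Delta\cdot\Sigma$. Since $0\leq\Delta\leq Y$, we
have $0\leq\Delta'\leq T\Psi_T$ and $0\leq\Delta-\Delta'\leq Y-T\Psi_T$. In
particular, $|\Delta-\Delta'|$ is disjoint from $|W-\Psi_T|$. By
Lemma~\ref{lem:int}\eqref{int:sym},
\[
(\Psi_T\cdot\Delta\cdot\Sigma)
=(W\cdot\Delta\cdot\Sigma)-\bigl((W-\Psi_T)\cdot\Delta'\cdot\Sigma\bigr)
\leq\eta+(\Delta'\cdot\Psi_T\cdot\Sigma).
\]
The class $H-T\Psi_T$ is nef by Lemma~\ref{lem:nef}\eqref{nef:min}. Hence
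\[
(\Delta'\cdot\Psi_T\cdot\Sigma)\leq(\Delta'\cdot H\cdot\Sigma)/T
\leq(\Psi_T\cdot H\cdot\Sigma),
\]
which tends to zero uniformly in $j$ by induction. So does
$(\Psi_T\cdot P_i^a\cdot\theta)$, and $\eta$ was arbitrary.
\end{proof}

We now run Siu's induction. Fix $\ell>0$ with $H^0(X,\ell K)\neq0$, and let
$\fb\subset\Orb_X$ be the base ideal of this linear system. We write $Z_X(\fb)$
for its divisor on a birational model of $X$.

\begin{lem}\label{lem:siu}
After multiplying $\beta$, $Y$ and the $Z_j$ by a power of $p$, there is a
constant $\mu$ with the following property. For all $d\geq0$ and $T$, there are
an $m$ and an ideal divisor $U$ with $\ord_{X'}U=0$ such that, for
$D=m\beta+dK$,
\begin{enumerate}
\item $D+d\mu L-U$ is nef;
\item $D-U$ is nef on $|W-\Psi_T|$; and
\item $U|_{X'}\leq\bigl((m-1)Z_j+Y\bigr)|_{X'}+\lfloor d/\ell\rfloor Z_X(\fb)$
for every $j$.
\end{enumerate}
\end{lem}
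\begin{proof}
We first choose the constants. Let $A=(n+1)L$. Let $A'$ be a multiple of $L$
such that $A'-A+iK$ is generated on $X$ for $0\leq i<\ell$. After scaling,
$\beta$ is a line bundle, $Y=Z(\fc)$, and the classes
\begin{equation}\label{eq:margin}
\beta-Y-A'-K-(n+1)L,\qquad \beta-Y+sK-(n+2)L\quad(0\leq s\leq1)
\end{equation}
are nef. Choose an integer $h\geq1$ such that $hL\pm\beta$ and $hL+\beta+K$ are
nef. Then $hL-Y$ is nef. Put $\mu=h+n+1$.

Let $\Theta$ be an effective divisor on $X$ with
$\Orb_X(-\Theta)\subset\fc\Orb_X$, and choose $q_0$ with
$\Orb_X(-\Theta)^{[1/q_0]}=\Orb_X$. Let $\delta$ be a negative power of $p$
such that $2\delta q_0\leq1$ and $L-2\delta\Theta$ is ample. For any effective
divisor $\Theta'$ on $X$ and $q\gg0$, the trace
\begin{equation}\label{eq:surj}
F_*\Orb_X(K+qA-2\delta q\Theta-\Theta')\to\Orb_X(K+A)
\end{equation}
is surjective, as in the last part of Lemma~\ref{lem:tau}. Its source is
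$0$-regular by Serre vanishing, and hence generated. Let $\delta'$ be a
negative power of $p$ with $\delta'h\leq\delta$.

Given $d$ and $T$, put $T_i=(p/\delta')^{d-i}T$ and choose $m\geq\max(d,T_0)$.
We extend $m\beta$ to $\fX_m$ and put $D_i=m\beta+iK$. Let
\[
\fu_0=\sum_j\tau\bigl((m-1)Z_j+Y\bigr),\qquad
\fw_i=\fu_0\,\fb^{\lfloor i/\ell\rfloor}\Orb_X.
\]
Then $Z(\fu_0)\leq(m-1)Z_j+Y$ for all $j$. By~\eqref{eq:margin} and
Proposition~\ref{prop:ext}\eqref{ext:gen} with $G=W$, the sheaf
$(\fu_0/t\fu_0)\otimes(D_0-A')$ is generated. It follows that $D_0-Z(\fu_0)$ is
nef and that $\fw_i\otimes(D_i-A)$ is generated for all $i$.

For $0\leq i\leq d$, we construct ideals $\fu_i$, with divisors $U_i$, such
that
\begin{enumerate}
\item[(1$_i$)] $D_i+i\mu L-U_i$ is nef;
\item[(2$_i$)] $D_i-U_i$ is nef on $|W-\Psi_{T_i}|$; and
\item[(3$_i$)] $\fu_i\Orb_X\supset\fw_i$.
\end{enumerate}
The lemma then holds with $U=U_d$. We have settled $i=0$. Given $\fu_i$ with
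$i<d$, put
\[
N=\delta'T_i=pT_{i+1},\qquad \ft=\tau\bigl((1-1/m)U_i\bigr).
\]
Define $t^N\ft\subset\fu_{i+1}\subset\ft$ by requiring that
$(\fu_{i+1}/t^N\ft)\otimes D_{i+1}$ is the subsheaf of
$(\ft/t^N\ft)\otimes D_{i+1}$ generated by all global sections.

For $\rho\in\{\delta,1\}$, consider
\[
Z=(1-\rho/m)U_i+\rho Y,\qquad Z'=Z+N\Psi_{T_i},\qquad Z''=Z+NW.
\]
We have
\[
D_i-Z=(1-\rho/m)(D_i-U_i)+\rho\bigl(\beta-Y+(i/m)K\bigr),
\]
and $\delta'hL-N\Psi_{T_i}$ is nef. By (2$_i$) and~\eqref{eq:margin},
Proposition~\ref{prop:ext} applies with $B=D_i$ and $\varepsilon=\rho(n+1)$.
Since $\tau(Z')\subset\ft$ and $\tau(Z'')\subset t^N\ft$, the sections that it
provides map to sections of $(\fu_{i+1}/t^N\ft)\otimes D_{i+1}$.

Take $\rho=1$. Part~\eqref{ext:gen} of the proposition gives
$\tau(Z')\subset\fu_{i+1}$. As $Z'\leq(1-1/m)U_i+2Y$, we get
$\fc^2\ft\subset\fu_{i+1}$. Hence
\[
G'=Z(\ft)+NW-U_{i+1}\geq NW-\min(2Y,NW)\geq N(W-\Psi_{T_{i+1}}).
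\]
The class $D_{i+1}-U_{i+1}$ is nef on $|G'|$ by
Lemma~\ref{lem:nef}\eqref{nef:gen}. This proves (2$_{i+1}$).

Take $\rho=\delta$. Let $\fe$ be as in part~\eqref{ext:lift} of the
proposition, and choose $\Theta'$ with $\Orb_X(-\Theta')\subset\fe$. Let $u$ be
a section of $\fw_i\otimes(D_i-A)$, and let $a$ be a section of the source
of~\eqref{eq:surj}. By (3$_i$) and the inequality $Z'\leq U_i+2\delta Y$, the
section $\sigma=u^qa$ vanishes along $\fe\cdot I(qZ')\Orb_X$. So
$\Tr_X(\sigma)=u\Tr_X(a)$ is a section of $\fu_{i+1}\Orb_X\otimes D_{i+1}$.
These sections generate $\fw_i\otimes D_{i+1}$, and $\fw_i\supset\fw_{i+1}$.
This proves (3$_{i+1}$).

Finally, let $B=D_i+(i+1)\mu L$ on $X$. The class
$B-(n+1)L-(1-1/m)U_i$ equals
\[
(1-1/m)(D_i+i\mu L-U_i)+\bigl(hL+\beta+(i/m)K\bigr)+(i\mu/m)L,
\]
which is nef. By Proposition~\ref{prop:ext}\eqref{ext:gen} with $G=W$, the
class $K+B-Z(\ft)$ is nef. By Lemma~\ref{lem:nef}\eqref{nef:eff}, this gives
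(1$_{i+1}$) on curves that are not contained in $|G'|$. On $|G'|$, we already
know that $D_{i+1}-U_{i+1}$ is nef.
\end{proof}

\begin{prop}\label{prop:derivative}
We have $\liminf_j\,(K\cdot P_j^{n-1})\geq\kappa\,v(\beta)^{(n-1)/n}$.
\end{prop}
\begin{proof}
The statement is invariant under scaling, so we can apply Lemma~\ref{lem:siu}.
We take $d$ to be a positive multiple of $\ell$. By
Lemma~\ref{lem:int}\eqref{int:pos},
\[
(D\cdot P_j^{n-1})\geq\sum_E\ord_E(W)\,\bigl(E\cdot(D-U)\cdot P_j^{n-1}\bigr).
\]
The components in $|W-\Psi_T|$, among them $X'$, contribute non-negatively. The
others satisfy $\ord_E\Psi_T=\ord_EW$. Thus
\[
(D\cdot P_j^{n-1})\geq\bigl(X'\cdot(D-U)\cdot P_j^{n-1}\bigr)
-d\mu\,(\Psi_T\cdot L\cdot P_j^{n-1}).
\]
Put $M=K-Z_X(\fb)/\ell$, which is nef, and $\kappa_\ell=(M^n)^{1/n}$. On a
birational model of $X'$, the class $D-U$ is the sum of
$(m-1)P_j+(\beta-Y)+dM$ and an effective divisor. By the Khovanskii--Teissier
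inequality \cite[\S1.6]{Laz},
\[
\bigl(X'\cdot(D-U)\cdot P_j^{n-1}\bigr)\geq
(m-1)(X'\cdot P_j^n)+d\kappa_\ell\,(X'\cdot P_j^n)^{(n-1)/n}.
\]
Let $j\to\infty$, with $m$ and $U$ fixed. The first part of
Lemma~\ref{lem:tube} gives
\[
\liminf_j\,(K\cdot P_j^{n-1})\geq\kappa_\ell\,v(\beta)^{(n-1)/n}
-\frac{v(\beta)}{d}-\mu\sup_j\,(\Psi_T\cdot L\cdot P_j^{n-1}).
\]
Now let $d$ and $T$ tend to infinity and use the second part. To conclude,
$\sup_\ell\kappa_\ell=\kappa$ by Fujita's approximation theorem, which holds in
characteristic $p$ \cite{Tak}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:big}]
Fix $q$, and put $f(x)=v(L+xK)$ for $x\in\Lambda\cap[0,q]$. By
Corollary~\ref{cor:perturb} and Proposition~\ref{prop:derivative}, there is a
constant $c$, independent of $x$, such that
\[
f(x+s)\geq f(x)+ns\kappa f(x)^{(n-1)/n}-cs^2
\]
whenever $f(x)>0$ and $0\leq s\leq1$. Let $0<\kappa'<\kappa$ and
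$g(x)=(1+\kappa'x)^n$. If $s$ is a sufficiently small negative power of $p$,
then on $[0,q]$ we have
\[
g(x+s)\leq g(x)+ns\kappa g(x)^{(n-1)/n}-cs^2.
\]
Since $f(0)\geq(L^n)\geq g(0)$, induction gives $f\geq g$ at all multiples of
$s$. Hence $f(q)\geq(\kappa q)^n$, that is, $v(K+L/q)\geq\kappa^n$.

Apply Corollary~\ref{cor:perturb} with $\beta=K+L/q$, $\gamma=-L$ and $s=2/q$.
This gives $v(K-L/q)\geq\kappa^n-O(1/q)$. For $q\gg0$, let $Z$ be admissible
for $K-L/q$. We work on the normalized blow-up $\fW$ of an ideal that defines
$Z$. For small positive $\varepsilon\in\Lambda$, the class
\[
K-(1+\varepsilon)Z=(K-L/q-Z)+(L/q-\varepsilon Z)
\]
is ample on $W$, with self-intersection at least $(X'\cdot(K-L/q-Z)^n)$. Its
sufficiently divisible multiples are line bundles on $\fW$, and not only on
$W$. All their sections on $W$ lift to $\fW$ by Serre vanishing, and give
sections of multiples of $K$ on $\fX$. This proves the second assertion, and
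the inequality $\geq$ in the first. The inequality $\leq$ is semicontinuity.
\end{proof}

\section{Flattening and algebraization}\label{sec:alg}
In this section $(R,\fm)$ is any complete local noetherian ring. All formal
schemes are proper over $\spf R$, with projective closed fiber, unless stated
otherwise.

A formal scheme is \emph{projective} if it has a line bundle that is ample on
the closed fiber. It is then the completion of a projective $R$-scheme.
Blow-ups, closed formal subschemes and finite covers of projective formal
schemes are projective. A formal scheme is \emph{algebraizable} if it is the
completion of a proper algebraic space. Completion of proper algebraic spaces
is fully faithful and induces an equivalence on coherent sheaves.

A formal scheme is \emph{integral} if it is non-empty and products of non-zero
ideals are non-zero. A morphism $g\colon\fY\to\fZ$ is \emph{dominant} if
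$\Orb_\fZ\to g_*\Orb_\fY$ is injective. For an ideal $\cI$ on $\fZ$, we write
$\fZ_\cI$ and $\fY_\cI$ for the blow-ups of $\cI$ and $\cI\Orb_\fY$.

\begin{lem}\label{lem:blowup}
Let $\fZ$ be integral and let $\cI\neq0$. Then $\fZ_\cI$ is integral and
dominates $\fZ$. The blow-up of a non-zero ideal on $\fZ_\cI$ is the blow-up of
a non-zero ideal on $\fZ$. If $\fY\to\fZ$ is dominant, then so is
$\fY_\cI\to\fZ_\cI$.
\end{lem}
\begin{proof}
An ideal that becomes zero on the blow-up of $\cI$ is killed by a power of
$\cI$. So $\pi\colon\fZ_\cI\to\fZ$ is dominant. Let $\cJ$ be an ideal on
$\fZ_\cI$. For $d\gg0$, the sheaf $\cJ_d=\pi_*(\cI^d\cJ)$ is an ideal contained
in $\cI^d$, and it generates $\cI^d\cJ$. It follows that $\fZ_\cI$ is integral,
and that the blow-up of $\cJ$ is that of $\cI\cJ_d$. If $\cJ$ vanishes on
$\fY_\cI$, then $\cI^e\cJ_d$ vanishes on $\fY$ for some $e$. So $\cJ_d=0$ and
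$\cJ=0$.
\end{proof}

The next lemma is a case of McQuillan's formal flattening theorem \cite{McQ}.
As our closed fibers are projective, Hironaka's method \cite{Hir} gives a short
proof.

\begin{lem}\label{lem:flat}
Let $g\colon\fY\to\fZ$ be dominant, with $\fZ$ integral. Then there is a
non-zero ideal $\cI$ such that $\fY_\cI\to\fZ_\cI$ is flat and surjective.
\end{lem}
\begin{proof}
Embed the closed fiber of $\fY$ in a projective space. Let $\chi\neq0$ be the
largest Hilbert polynomial of a fiber of $g$, with respect to eventual
domination. A flat family of subschemes of fibers with polynomial $\chi$ is a
base change of $g$. So the corresponding relative Hilbert space is a proper
monomorphism to $\fZ$ modulo each power of $\fm$. It is therefore a closed
formal subscheme $V(\cI)$, universal for making $g$ flat with polynomial
$\chi$. If $\cI=0$, we are done.

Otherwise, we claim that all fibers of $\fY_\cI\to\fZ_\cI$ have polynomial less
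than $\chi$. Suppose that this fails at $z\in\fZ_\cI$, with local ring
$(A,\fn)$. Then $\cI A=(e)$ for a non-zero-divisor $e\in\fn$, and $\fY_\cI$ and
$\fY\times_\fZ\fZ_\cI$ have the same fiber at $z$. Let $M$ be a local ring of
the latter at a point over $z$. As $\fY_\cI$ is cut out by the $e$-power
torsion, the annihilator of $e$ in $M$ lies in $\fn M$. This implies that
\[
e\colon M/\fn M\to M/e\fn M
\]
is injective. Since $M/eM$ is flat over $A/(e)$, the local criterion shows that
$M/e\fn M$ is flat over $A/e\fn$. By the universal property,
$e\in e\fn+\fn^r$ for all $r$. Hence $e=0$, a contradiction.

By Gotzmann's description \cite{Got}, Hilbert polynomials of projective schemes
correspond to finite non-increasing sequences of natural numbers, ordered
lexicographically. This is a well-ordering. So the process stops, and we
conclude by Lemma~\ref{lem:blowup}.
\end{proof}

\begin{prop}\label{prop:alg}
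Let $g\colon\fY\to\fX$ be a morphism such that $\fY$ is projective and the
kernel of $\Orb_\fX\to g_*\Orb_\fY$ is nilpotent. Then $\fX$ is algebraizable.
\end{prop}
\begin{proof}
Over an affine open $\spf A\subset\fX$, the hypothesis says that $g$ is the
completion of a projective surjection onto $\spec A$. It is thus inherited by
closed formal subschemes of $\fX$. By noetherian induction, we may assume that
$V(\cI)$ is algebraizable for every $\cI\neq0$, and that $\fX\neq\emptyset$.

If $\cI\cap\cJ=0$ for two non-zero ideals, we glue the algebraizations of
$V(\cI)$ and $V(\cJ)$ along that of $V(\cI+\cJ)$.

Suppose next that $\cN\neq0$ is an ideal with $\cN^2=0$. Let $S$ algebraize
$V(\cN)$, and regard $\cN$ as a coherent sheaf on $S$. Put
$\cN_r=\cN/(\cN\cap\fm^r\Orb_\fX)$. The pushouts of $S$ and $\fX/\fm^r$ along
$S/\fm^r$ form a compatible system of extensions of $S$ by the $\cN_r$. Such
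extensions are classified by $\Ext^1(L_{S/R},-)$, with automorphisms
$\Ext^0(L_{S/R},-)$ \cite[III.1.2]{Ill}. By the Artin--Rees lemma and the
theorem on formal functions,
\[
\Ext^1(L_{S/R},\cN)=\varprojlim_r\Ext^1(L_{S/R},\cN_r).
\]
The modules $\Ext^0(L_{S/R},\cN_r)$ have finite length, so they satisfy the
Mittag-Leffler condition. Hence the system comes from an extension of $S$ by
$\cN$, and this algebraizes $\fX$.

In the remaining case, $\fX$ is integral and $g$ is dominant. Choose $\cI$ as
in Lemma~\ref{lem:flat}. The fibers of the faithfully flat map
$\fY_\cI\to\fX_\cI$ define a monomorphism from $\fX_\cI$ to the Hilbert scheme
of $\fY_\cI$. It is proper, hence a closed immersion. So $\fX_\cI$ is the
completion of a projective scheme $S'$.

Let $S_j$ algebraize $V(\cI^j)$. Then $\mathfrak S=\varinjlim S_j$ is a
noetherian formal algebraic space, with an ideal of definition that algebraizes
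$\cI$. The blow-up of this ideal is the completion of $S'$ along the
exceptional divisor. Indeed, modulo the $j$th power of the ideal, both are
proper algebraic spaces with the same $\fm$-adic completion. An admissible
blow-up is a formal modification. By Artin's contraction theorem
\cite[Thm.~3.1]{Art70}, in the form \cite[Tag~0GIB]{Stacks} for excellent
bases, it is the completion of a proper morphism $S'\to S$ of algebraic spaces
that is an isomorphism outside $S_1$.

Modulo $\fm^r$, the maps $S'\to S$ and $\fX_\cI\to\fX$ realize the same formal
modification. By the uniqueness in \cite[Thm.~3.1]{Art70}, the $\fm$-adic
completion of $S$ is $\fX$. The schematic image of $S'$ in $S$ is proper over
$R$, and has the same completion because $\fX_\cI\to\fX$ is dominant.
\end{proof}

\begin{prop}\label{prop:moishezon}
Let $R$ be a domain. Let $\fX$ be flat over $R$, with geometrically integral
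closed fiber of dimension $n$. Suppose that a line bundle on $\fX$ has $n+1$
sections that are algebraically independent over $R$. Then $\fX$ is dominated
by a projective formal scheme.
\end{prop}
\begin{proof}
Choose an injective local map from $R$ to a complete discrete valuation ring
$V$. If $\spf A\subset\fX$ is a non-empty affine open, then $A$ is the
completion of a free $R$-module, so it embeds in the domain
$A\widehat\otimes_RV$. In the same way, the restriction maps between such rings
are injective. Hence $\fX$ is integral.

Blowing up the base ideal of the sections, we obtain a morphism from an
integral formal scheme to the completion of $\mathbb P^n_R$. It is dominant,
since its kernel is algebraizable and the sections are algebraically
independent. By Lemmas~\ref{lem:blowup} and~\ref{lem:flat}, there is a non-zero
ideal $\cI$ on $\fX$ such that $\fX_\cI$ is flat over a blow-up of
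$\mathbb P^n_R$. At closed points, the target has dimension $\dim R+n$ and the
source has dimension at most $\dim R+n$. So the morphism is finite, and
$\fX_\cI$ is projective.
\end{proof}

\section{Proof of Main Theorem}\label{sec:main}
\begin{proof}[Proof of Main Theorem]
Let $\fX$ be a formal deformation of $X$ over $R$. We may assume that
$n=\dim X\geq1$. Any algebraization of $\fX$ is flat. By
Proposition~\ref{prop:alg}, it is enough to dominate
$\fX\otimes R/\mathfrak p$ by a projective formal scheme for each minimal prime
$\mathfrak p$. So we may assume that $R$ is a domain. By
Proposition~\ref{prop:moishezon}, we need a line bundle with $n+1$
algebraically independent sections.

In case~\eqref{main:p}, the domain $R$ has characteristic $p$. It therefore has
an injective local map to $V=k'[[t]]$ for some algebraically closed field $k'$.
The cohomology of a line bundle on $\fX$ is a perfect complex that commutes
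with base change, so
\[
H^0(\fX,aK)\otimes_Rk'((t))=H^0(\fX\widehat\otimes_RV,aK)\otimes_Vk'((t))
\]
for all $a$, compatibly with products. By Theorem~\ref{thm:big}, there is an
$a$ for which the right-hand side generates a domain of transcendence degree at
least $n+1$. So some $n+1$ elements of $H^0(\fX,aK)$ are algebraically
independent.

In case~\eqref{main:0}, first let $k=\mathbb C$, and consider the Kuranishi
family of $X$ over the reduction of its base. Koll\'ar proves that for
sufficiently divisible $a$, the reflexive power $\omega^{[a]}$ of the relative
canonical sheaf is invertible, and that its direct image is locally free and
commutes with base change \cite[Thm.~1, Lem.~10 and \P13]{Kol}. Thus, on the
miniversal formal deformation over the reduced hull, $\omega^{[a]}$ is a line
bundle and all of its sections on $X$ lift.

Modulo each power of the maximal ideal, $\omega^{[a]}$ is the direct image of
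$\omega^{\otimes a}$ from the smooth locus. In characteristic zero, this sheaf
and the reduced hull commute with field extensions. Since $X$ is defined over a
field that embeds in $\mathbb C$, the same statement holds for any $k$. As $R$
is reduced, $\fX$ is pulled back from the reduced hull. We now lift $n+1$
algebraically independent sections of $\omega_X^{[a]}$ to $\fX$. By flatness,
they remain algebraically independent.
\end{proof}

\begin{proof}[Proof of Corollary]
Let $\mathcal M$ be the stack of flat, proper and finitely presented algebraic
spaces over $k$. It is limit preserving, is homogeneous for affine morphisms,
has representable diagonal, and satisfies openness of versality
\cite[Tag~0D1D]{Stacks}. The miniversal formal deformation of $X$ is effective
by the Main Theorem. By Artin's algebraization theorem \cite{Art69},
\cite[Thm.~1.5]{CJ}, it is induced by a morphism $S\to\mathcal M$ from a
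pointed $k$-scheme of finite type. After shrinking $S$, this morphism is
formally versal at all closed points, and hence smooth \cite[Prop.~2.5]{HR}.
Its image is an open substack with a smooth presentation.
\end{proof}

If $k=\mathbb C$, the map from the analytic germ of $S$ to the Kuranishi space
is an isomorphism on completed local rings, and therefore an isomorphism. This
is the statement of \cite[Conj.~15]{Kol}.

\section{Comparison with other results}\label{sec:comparison}

\subsection{Koll\'ar's theorem}
Koll\'ar \cite{Kol} extends each step of a minimal model program from the
closed fiber to an analytic family over a reduced base. He deduces that the
plurigenera are constant and that the nearby fibers are projective. In
characteristic zero, our contribution is only the passage from his theorem to
effectivity over the entire, possibly non-reduced, deformation space.
Sections~\ref{sec:models}--\ref{sec:siu} do not use his result or the minimal
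model program. They give the volume of $K$, but not the individual plurigenera.

\subsection{Algebraization of formal schemes}
The proof of Proposition~\ref{prop:alg} follows Artin's proof that Moishezon
spaces are algebraic \cite[\S7]{Art70}. McQuillan \cite{McQ} proves formal
flattening in much greater generality, and shows that algebraizability depends
only on the reduction. He also gives an algebraization theorem under a nefness
hypothesis on a sheaf that is given on the formal scheme. We claim little
novelty for Section~\ref{sec:alg}. The difficulty in our situation is to find
such a sheaf, since the base locus of $K_X$ is not known to deform.

\subsection{Morse inequalities}
For line bundles that extend to $\fX$, the numerical bound in
Theorem~\ref{thm:morse} is the classical one of Demailly and Siu
\cite[\S2.2]{Laz}. Its transcendental analogue on K\"ahler manifolds was
conjectured in \cite[\S10]{BDPP}; see \cite{WN,Tos}. The deduction of
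orthogonality and of a bound for the derivative of the volume from such an
inequality is taken from \cite{BDPP,BFJ09}. Models and the energy come from
non-archimedean pluripotential theory \cite{BFJ15}, where the generic fiber is
projective. Modifying an ideal along the sections of its reduction is in the
spirit of Langton's argument \cite{Lan}.

\subsection{Extension of pluricanonical forms}
Lemma~\ref{lem:siu} adapts the induction of Siu \cite{Siu}, Kawamata \cite{Kaw}
and P\u{a}un \cite{Pau}. Test ideals of pairs are due to Hara and Yoshida
\cite{HY}. Proving that they are generated through the regularity of Frobenius
direct images is standard; see \cite{Mus}. For K\"ahler families over the
complex numbers, where an ample line bundle is also missing, there are recent
results on volumes \cite{HLR} and on plurigenera \cite{LPWZ}.

\subsection{Remaining cases}
The Frobenius morphism enters our proof in two places: in the extension of
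$q\beta$ to order $q$ in Lemma~\ref{lem:depth}, and in
Proposition~\ref{prop:ext}. Section~\ref{sec:alg} is valid in mixed
characteristic. So the Main Theorem for smooth $X$ and arbitrary $R$ would
follow from Theorem~\ref{thm:big} over discrete valuation rings of mixed
characteristic, which we have not proved. Koll\'ar expects the plurigenera to
be constant also when the closed fiber is only an algebraic space \cite{Kol}.
Our argument starts from the ample class $L$ and gives nothing in that case.

\appendix
\section{Counting sections}
\begin{lem}\label{lem:free}
Let $\cF$ be a coherent sheaf on a proper scheme over $k[t]/t^q$, flat over
this ring. Then $H^0(\cF)$ contains a free submodule $M$ of rank at least
$h^0(\cF/t\cF)-h^1(\cF/t\cF)$ such that $M/tM$ injects into $H^0(\cF/t\cF)$.
\end{lem}
\begin{proof}
The cohomology of $\cF$ is computed by a minimal complex $E^0\to E^1\to\cdots$
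of free modules, where $E^i/tE^i=H^i(\cF/t\cF)$. In Smith normal form, the
first map kills at least $\operatorname{rank}E^0-\operatorname{rank}E^1$ basis
vectors.
\end{proof}

\begin{lem}\label{lem:count}
Let $W$ be a projective scheme of dimension $n\geq1$ over an algebraically
closed field. Let $P$ be a nef line bundle and let $\nu$ be a generated line
bundle. Then
\begin{align*}
h^0(aP-a\nu)&\leq(P^n)\,a^n/n!+o(a^n),\\
h^0(aP-a\nu)-h^1(aP-a\nu)&\geq\bigl((P^n)-n(P^{n-1}\cdot\nu)\bigr)a^n/n!-o(a^n).
\end{align*}
\end{lem}
\begin{proof}
By Fujita's theorem, $h^i(aP)=O(a^{n-1})$ for $i>0$ \cite[\S1.4]{Laz}, so
$h^0(aP)=(P^n)a^n/n!+o(a^n)$. A general section of $\nu$ is a
non-zero-divisor, which gives the first inequality. Let $H$ be its divisor.
Restricting $aP$ to $aH$, we see that the left-hand side of the second
inequality is at least $h^0(aP)-h^1(aP)-h^0(aP|_{aH})$. Finally,
\[
h^0(aP|_{aH})\leq\sum_{j<a}h^0\bigl((aP-j\nu)|_H\bigr)\leq a\,h^0(aP|_H)
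=\frac{(P^{n-1}\cdot\nu)}{(n-1)!}\,a^n+o(a^n).\qedhere
\]
\end{proof}

\end{document}
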